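\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Vin}{V_{\mathrm{in}}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1}. \emph{#2}.}

\begin{document}

\title[Harmonic map heat flow]{On the non-uniqueness of the harmonic map heat flow after Type I blowup in three dimensions and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow on a closed manifold of dimension $d\geq3$, where it is energy supercritical. Struwe asked whether weak solutions that obey his monotonicity formula are unique. Germain et al. gave counterexamples that start from singular maps. We show that uniqueness fails for smooth initial data, and even on an open set of them. Every closed manifold of dimension larger than $d$ carries a target metric for which, in each homotopy class, an open set of smooth maps has a continuum of continuations past the first singularity. These solutions are smooth except at one point of space-time and satisfy the local energy identity and the monotonicity formula. For round spheres we obtain smooth data with two continuations, which lie in different homotopy classes when $3\leq d\leq6$. The proof carries through the singular time the method of Collot and Zhang for the Keller-Segel system, which combines a spectral gap in the parabolic zone with weighted $L^\infty$ bounds outside of it.
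\end{abstract}

\maketitle

\section{Introduction}

\subsection{The harmonic map heat flow}

Let $(M,g)$ and $(N,h)$ be closed connected Riemannian manifolds, and let $d=\dim M$. This article concerns the harmonic map heat flow
\begin{equation}\label{flow}
\partial_tu=\tau(u),\qquad u(0)=u_0:M\to N,
\end{equation}
where $\tau(u)=\operatorname{tr}\nabla du$. It is the gradient flow of the energy $\int_Me(u)$, with $e(u)=\frac12|du|^2$, and was introduced by Eells and Sampson \cite{ES} to deform a map into a harmonic one. Once $N$ is isometrically embedded in a Euclidean space, \eqref{flow} becomes the semilinear system $\partial_tu-\Delta u=A(u)(\nabla u,\nabla u)$, which gives a meaning to weak solutions. A general reference is \cite{LW}.

A smooth map $u_0$ generates a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$ the gradient becomes unbounded, and the blow-up is of type I when $(T-t)\|du(t)\|_{L^\infty}^2$ stays bounded. On $\R^d$ the equation is invariant under $u\mapsto u(\lambda x,\lambda^2t)$, which multiplies the energy by $\lambda^{2-d}$.

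Smooth solutions satisfy the two local laws
\begin{equation}\label{laws}
\partial_te(u)-\operatorname{div}\langle du,\partial_tu\rangle=-|\partial_tu|^2,\qquad
\operatorname{div}\big(e(u)g-u^*h\big)=-\langle\partial_tu,du\rangle .
\end{equation}
We call a weak solution on a time interval $I$ \emph{conservative} if it belongs to $H^1(M\times I)\cap C(I;H^1(M))$ and satisfies \eqref{laws} in the sense of distributions. Such a solution satisfies the energy identity and Struwe's monotonicity formula \cite{S88}, since both are obtained by testing \eqref{laws}. Partial regularity theory usually asks only for an inequality in the first law, see \cite{Fe,LW}.

\subsection{The two-dimensional case}

For $d=2$ the energy is scale invariant. Struwe \cite{S85} constructed a global weak solution with finitely many singular points, and singularities do occur \cite{CDY}. Freire \cite{Fr} proved that this is the only weak solution with nonincreasing energy. Other continuations of smooth data exist \cite{BDH,To}, but their energy jumps upwards. In particular, conservative solutions are unique on surfaces.

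\subsection{The higher dimensional case}

For $d\geq3$, smooth solutions may blow up \cite{CG,CD}, and global weak solutions were constructed by Chen and Struwe \cite{CS}. Coron \cite{Co} found singular data with infinitely many weak solutions. His argument uses a solution that violates the monotonicity formula, and Struwe \cite{S96} asked whether this formula restores uniqueness. For \emph{singular} data the answer is negative. Germain and Rupflin \cite{GR} found homogeneous maps on $\R^d$ from which several forward self-similar solutions (expanders) emerge. Germain, Ghoul and Miura \cite{GGM} obtained, from equivariant singular data, two stable solutions that satisfy the local energy inequality.

For \emph{smooth} data the flow must first create the singularity. Backward self-similar solutions (shrinkers) into round spheres were found by Fan \cite{Fa} and Gastel \cite{Ga}. Ilmanen \cite{Il} described the scenario in which a shrinker on $\R^d$ is followed by one of several expanders, and Biernat and Bizo\'n \cite{BB} studied it by asymptotic and numerical methods. These solutions have infinite energy, and the shrinkers involved are unstable. For maps into $\Sp^d$ with $3\leq d\leq6$, there is a shrinker that is stable under corotational perturbations \cite{BDS,AKS}; see also \cite{Wi} for perturbed targets. According to \cite{BB}, it has only one continuation, which suggests that uniqueness might hold for generic data.

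Related results are known for other equations. Multiple continuations of radial solutions of the semilinear heat equation were found in \cite{FM}. For mean curvature flow see \cite{IW,LZ}. For Ricci flow see \cite{AK}, and \cite{St}, where conical shrinkers are realized on closed manifolds.

To our knowledge, two questions remained open for \eqref{flow}. Can a smooth map on a closed manifold have two continuations that satisfy the monotonicity formula? If so, can this be avoided by a small perturbation of the initial map?

\subsection{Main results}

Our first result answers both questions, in every dimension $d\geq3$ and on every domain. No symmetry is imposed on the data.

\begin{theorem}[Non-uniqueness on an open set of smooth data]\label{th1}
Let $d\geq3$ and let $N$ be a closed connected manifold with $\dim N>d$. There is a smooth metric $h$ on $N$ with the following property. For every closed connected $(M,g)$ of dimension $d$, each homotopy class of smooth maps $M\to N$ contains a nonempty subset $\mathcal O$, open for the $C^2$ topology, such that for every $u_0\in\mathcal O$ there are $T>0$, $x_*\in M$ and solutions $(u^\gamma)_{\gamma\in[0,1]}$ of \eqref{flow} on $M\times[0,2T]$ satisfying:\\
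$(\mathrm i)$ \emph{One self-similar singularity}: $u^\gamma$ is smooth away from $(x_*,T)$, and
\begin{equation}\label{typeI}
|du^\gamma|^2+|\partial_tu^\gamma|\lesssim\big(\operatorname{dist}(x,x_*)^2+|t-T|\big)^{-1}.
\end{equation}
There are $\kappa>0$ and a self-similar solution $\cU$ of the form \eqref{defU} such that, in suitable coordinates centred at $x_*$,
\begin{equation}\label{asym}
\operatorname{dist}\big(u^\gamma(x,t),\cU(x,t-T)\big)\lesssim(|x|^2+|t-T|)^{\kappa/2}.
\end{equation}
In particular, there is type I blow-up at time $T$.\\
$(\mathrm{ii})$ \emph{Conservation laws}: $u^\gamma$ is a conservative weak solution on $[0,2T]$.\\
$(\mathrm{iii})$ \emph{Non-uniqueness}: the solutions coincide on $[0,T]$, and if $\gamma\neq\gamma'$ then $u^\gamma(t)\neq u^{\gamma'}(t)$ for all $t>T$ close to $T$.
\end{theorem}

Our second result treats the standard targets. It shows that the initial map does not even determine the homotopy class after the singular time.

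\begin{theorem}[Non-uniqueness for round spheres]\label{th2}
For every $d\geq3$ there is an integer $q$, with $q=d$ if $3\leq d\leq6$, such that the following holds. For every closed connected $(M,g)$ of dimension $d$, each homotopy class of maps from $M$ to the round sphere $\Sp^q$ contains a smooth map $u_0$ with two solutions $u^0,u^1$ that satisfy $(\mathrm i)$, $(\mathrm{ii})$ and $(\mathrm{iii})$, each with its own $\cU$. If $3\leq d\leq6$ and $t>T$, then $u^0(t)$ is homotopic to $u_0$ and $u^1(t)$ is not.
\end{theorem}

\begin{remark}
\begin{itemize}
\item The solutions are smooth at time $2T$, so they extend to global weak solutions by \cite{CS}.
\item The metric in Theorem \ref{th1} is built for the purpose. We do not claim that the data of Theorem \ref{th2} form an open set, so there is no conflict with the picture proposed in \cite{BB} for round spheres.
\item We do not determine which continuations, if any, are limits of the Ginzburg-Landau approximation used in \cite{CS}.
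\end{itemize}
\end{remark}

\subsection{Novelties}

Our starting point is the method of Collot and Zhang \cite{CZ}, which refines \cite{CRS} and shows that the radial self-similar profiles of the Keller-Segel system arise from localized data. It controls the parabolic zone by a spectral gap in a Gaussian space, and the exterior by supersolutions with sharp weights. The finitely many unstable modes are cancelled by compactly supported corrections of the data. We observe that one supersolution serves on both sides of the singular time, and that after this time the spectral gap can be taken in the space with the inverse Gaussian weight. A single fixed point argument then produces the solution before and after blow-up. An unstable mode of the shrinker imposes a condition on the data, whereas an unstable mode of the expander is a free parameter. The latter is the mechanism of Jia and \v Sver\'ak \cite{JS}, used in \cite{LP} for the Keller-Segel system with singular data.

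The second new ingredient is an explicit shrinker, in every dimension $d\geq3$, whose stability without symmetry can be proved by hand. We prescribe the profile and deduce the target metric from it. Targets adapted to an explicit self-similar solution were used for wave maps in \cite{DG}. Removing the correction of the data by varying the blow-up parameters is a device found, for instance, in \cite{Do}.

\subsection*{Organization of the paper}
Section \ref{s2} introduces the self-similar solutions and the linearized operators. In Section \ref{s3} we construct the target metric and the profiles of Theorem \ref{th1} and prove the spectral gap. In Section \ref{s4} we construct solutions on $M$ from an arbitrary pair of profiles and prove both theorems. The Appendix provides the profiles for round spheres.

\section{Notations}\label{s2}

\subsection{The self-similar framework}

A \emph{pair of profiles} consists of two smooth maps $U_\pm:\R^d\to N$ such that
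\begin{equation}\label{profile}
\tau(U_\pm)\pm\tfrac12dU_\pm(y)=0,\qquad |dU_\pm|\lesssim\langle y\rangle^{-1},
\end{equation}
and such that $U_-(r\omega)$ and $U_+(r\omega)$ converge as $r\to\infty$, uniformly in $\omega\in\Sp^{d-1}$, to the same nonconstant map $U_\infty(\omega)$. Here $dU(y)$ is the derivative along the position vector. We set
\begin{equation}\label{defU}
\cU(x,t)=U_\pm\Big(\frac{x}{\sqrt{|t|}}\Big)\ \text{ for }\pm t>0,\qquad \cU(x,0)=U_\infty\Big(\frac x{|x|}\Big).
\end{equation}

\begin{lemma}\label{lem:U}
The map $\cU$ is a smooth solution of \eqref{flow} on $\R^{d+1}\setminus\{0\}$, and $\cU(\lambda x,\lambda^2t)=\cU(x,t)$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Away from the origin, $\cU$ is continuous and has locally bounded spatial gradient. It solves the equation for $t\neq0$, hence also across $t=0$ in the sense of distributions. So $(\partial_t-\Delta)\cU$ is locally bounded, and $L^p$ and Schauder estimates give smoothness. The scale invariance is clear.
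\end{proof}

Throughout, $n=d-1$, $m=d-2$, $D=r\partial_r$ and $W_\pm(r)=r^me^{\pm r^2/4}$. For a target metric $d\psi^2+\sigma(\psi)^2d\omega^2$ and a corotational map $U(r\omega)=(\psi(r),\omega)$, the equation in \eqref{profile} reads
\begin{equation}\label{ode}
D^2\psi+\Big(m\pm\frac{r^2}2\Big)D\psi=W_\pm^{-1}D(W_\pm D\psi)=n\,(\sigma\sigma')(\psi).
\end{equation}

\subsection{Notations}

\emph{Weighted spaces.} We let $L^2_\pm$ be the space of sections of $U_\pm^*TN$ that are square integrable for $e^{\pm|y|^2/4}dy$, and $H^1_\pm$ the corresponding Sobolev space.

\emph{Linearized operators.} Along a map $u$, we write $\nabla$ for the pullback connection, $\Delta=\operatorname{tr}\nabla^2$, and $\cR_uV=\operatorname{tr}R^N(V,du)du$. The linearization of $\tau$ is $\Delta+\cR_u$. With $\nabla_y$ the covariant derivative along the position vector, we define
$$
L_\pm=-\Delta\mp\tfrac12\nabla_y-\cR_{U_\pm}.
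$$
Its quadratic form on $H^1_\pm$ is the second variation of $\int e(U)e^{\pm|y|^2/4}dy$ at $U_\pm$. Conjugation by $e^{\pm|y|^2/8}$ turns $L_\pm$ into $-\Delta+\frac{|y|^2}{16}\pm\frac d4-\cR_{U_\pm}$. Hence $L_\pm$ is self-adjoint on $L^2_\pm$, bounded below, and has compact resolvent.

We denote by $\cN$ the sum of the eigenspaces of $L_-$ with eigenvalue $\leq0$, and by $\Pi$ the orthogonal projection onto $\cN$. Let $\mathfrak s$ be the space of vector fields $X(y)=b+\lambda y+Ay$ with $b\in\R^d$, $\lambda\in\R$ and $A$ antisymmetric. Differentiating \eqref{profile} gives
\begin{equation}\label{sym}
L_-dU_-(y)=-dU_-(y),\qquad L_-dU_-(b)=-\tfrac12dU_-(b),\qquad L_-dU_-(Ay)=0 .
\end{equation}
We say that $U_-$ is \emph{stable} if $X\mapsto dU_-(X)$ is an isomorphism from $\mathfrak s$ onto $\cN$.

\emph{General notations.} The function $\chi:\R^d\to[0,1]$ is smooth and radial, with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for $|x|\geq2$. We write $f\lesssim f'$ if $f\leq Cf'$ with $C$ independent of the small parameters, and $f\asymp f'$ if $f\lesssim f'\lesssim f$.

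\section{Profiles and spectral gap in weighted norms}\label{s3}

If $\psi$ is increasing, and $P=(D\psi)^2$ and $G=\sigma(\psi)^2$, then the shrinker equation in \eqref{ode} is equivalent to the linear relation
\begin{equation}\label{PG}
nDG=DP+(2m-r^2)P .
\end{equation}
We therefore choose $P$, and recover $\psi$ and $\sigma$ from it. For a small parameter $0<a<1$, let
$$
\xi=\frac{r^2}{a+r^2},\qquad P=\xi(1-\xi)^n(1+ar^2)^{n-2},\qquad nG=P+\int_0^r(2m-s^2)P(s)\frac{ds}s .
$$
Then \eqref{PG} holds, and
\begin{equation}\label{DP}
\frac{DP}P=2-2d\,\xi+2(d-3)\tilde\xi,\qquad \tilde\xi=\frac{ar^2}{1+ar^2}\leq\min(\xi,ar^2).
\end{equation}
In this section, $o(1)$ refers to $a\to0$ and is uniform in $r$.

\begin{lemma}\label{lem:PG}
For $a$ small, $P\leq G$ and $G\asymp\xi$ on $(0,\infty)$. For $r\geq a^{1/3}$,
\begin{equation}\label{outer}
\xi=1-o(1),\qquad(1+r^4)P=o(1),\qquad G=\frac m{n^2}+o(1).
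\end{equation}
\end{lemma}

\begin{proof}
As $(1-\xi)(1+ar^2)\leq1$, we have $\xi(1-\xi)^n\leq P\leq\xi(1-\xi)^2\leq a^2r^{-4}$. Using $D\xi=2\xi(1-\xi)$ and dominated convergence in the variable $\xi$, we find
$$
\int_0^\infty P\frac{ds}s=\frac1{2n}+o(1),\qquad\int_0^rP\frac{ds}s\leq\frac\xi2,\qquad\int_0^{\sqrt a}P\frac{ds}s\gtrsim1,\qquad\int_0^\infty s^2P\frac{ds}s\leq\frac a2 .
$$
This gives \eqref{outer}, the bound $G\lesssim\xi$, and $G\gtrsim1$ for $r^2\geq a$. By \eqref{PG} and \eqref{DP}, for $r\leq1$,
$$
nD(G-P)=\big(2m(d\,\xi-(d-3)\tilde\xi)-r^2\big)P\geq(6\xi-r^2)P\geq0 .
$$
So $P\leq G$ for $r\leq1$, and also for $r\geq1$ by \eqref{outer}. Finally, $G\geq P\gtrsim\xi$ for $r^2\leq a$.
\end{proof}

\begin{lemma}\label{lem:profiles}
Let $\psi_-(r)=\int_0^r\sqrt P\,ds/s$ and $\psi_\infty=\psi_-(\infty)$. There are a smooth metric $h_0=d\psi^2+\sigma(\psi)^2d\omega^2$ on $\Sp^d$, where $0\leq\psi\leq\psi_*$, and a pair of corotational profiles $U_\pm=(\psi_\pm,\omega)$ into $(\Sp^d,h_0)$, such that $\sigma(\psi_-)^2=G$ and $\psi_+$ decreases from $\psi_*$ to $\psi_\infty$.
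\end{lemma}

\begin{proof}
\step1{The shrinker} The functions $\psi_-$ and $\sqrt G$ extend to smooth odd functions of $r$, both with derivative $a^{-1/2}$ at $0$. Hence $\sigma(\psi_-)=\sqrt G$ defines a metric on $\{\psi<\psi_\infty\}$ that is smooth at the pole, and $U_-$ is a diffeomorphism onto this ball. It solves \eqref{ode} by \eqref{PG}, and $|dU_-|^2=(P+nG)/r^2$ satisfies the bound in \eqref{profile}.

Near infinity, $r^4P$ is a positive analytic function of $r^{-2}$. So $\psi_-$ and $G$ are analytic in $r^{-2}$, the former with nonzero derivative, and $\sigma$ extends smoothly past $\psi_\infty$. Letting $r\to\infty$ in \eqref{ode} gives $n(\sigma\sigma')(\psi_\infty)=-\frac12\lim r^2\sqrt P<0$. We can thus extend $\sigma$ to an interval $[0,\psi_*]$ so that $\sigma'<0$ on $[\psi_\infty,\psi_*]$ and $\sigma(\psi)=\psi_*-\psi$ near $\psi_*$. This defines $h_0$.

\step2{The expander} Put $\varphi=\psi_*-\psi$ and $\varphi_\infty=\psi_*-\psi_\infty$. The equation becomes $D(W_+D\varphi)=W_+f(\varphi)$, where $f(\varphi)=n\varphi$ near $0$ and $f>0$ on $(0,\varphi_\infty]$. We extend $f$ to a smooth bounded function on $\R$. Let $\varphi_c$ be the regular solution with $\varphi_c(0)=0$ and $\varphi_c'(0)=c\geq0$. Uniformly in $c$, for $r\geq1$,
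\begin{equation}\label{tail}
|D\varphi_c|\lesssim W_+^{-1}\int_0^rW_+\frac{ds}s\lesssim r^{-2}.
\end{equation}
Hence $\sup_r\varphi_c$ is continuous in $c$. It vanishes at $c=0$. As $c\to\infty$, $\varphi_c(r/c)$ converges locally to the solution of $D^2\varphi+mD\varphi=f(\varphi)$ with slope $1$. This solution exceeds $\varphi_\infty$ somewhere: otherwise it would be increasing, $f(\varphi)$ would have a positive lower bound for $r\geq1$, and $\varphi$ would be unbounded. So $\sup_r\varphi_c=\varphi_\infty$ for some $c>0$. This $\varphi_c$ is increasing by the equation, and therefore tends to $\varphi_\infty$. The gradient bound follows from \eqref{tail}.
\end{proof}

\begin{lemma}\label{lem:stable}
For $a$ small enough, the shrinker $U_-:\R^d\to(\Sp^d,h_0)$ is stable.
\end{lemma}

\begin{proof}
Smooth sections with compact support in $\R^d\setminus\{0\}$ are dense in $H^1_-$, and we compute with those. The lower bounds below extend to $H^1_-$ by Fatou's lemma.

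\step1{Decomposition of the quadratic form} Write a section as $V=\phi\,\partial_\psi+B$, where $B(r,\cdot)$ is a vector field on the unit sphere $\Sp^{d-1}$. In this step, $\nabla$, $\operatorname{div}$ and $|\cdot|$ refer to that sphere. Let $d\mu=W_-dr/r$. The second variation of the weighted energy is
$$
Q=\iint\Big[(D\phi)^2+|\nabla\phi|^2+n(\sigma\sigma')'\phi^2+G\big(|DB|^2+|\nabla B|^2-m|B|^2\big)+4\sigma\sigma'\phi\operatorname{div}B\Big]d\mu\,d\omega .
$$
Applying $D$ to \eqref{ode} gives $W_-^{-1}D(W_-D\sqrt P)=(n(\sigma\sigma')'+r^2)\sqrt P$. With $\phi=\sqrt P\alpha$ we get
$$
Q=\iint\Big[P\big((D\alpha)^2+|\nabla\alpha|^2-r^2\alpha^2\big)+G\big(|DB|^2+|\nabla B|^2-m|B|^2\big)+2\,DG\,\alpha\operatorname{div}B\Big]d\mu\,d\omega .
$$
Spherical harmonics and the Hodge decomposition of $B$ split both $Q$ and the $L^2_-$ norm orthogonally.

If $\alpha=0$ and $\operatorname{div}B=0$, then $\int(|\nabla B|^2-m|B|^2)d\omega=\frac12\int|\nabla B+\nabla B^T|^2d\omega$. On this sector $Q\geq0$, with equality only if $B$ is a Killing field independent of $r$, that is, $V=dU_-(Ay)$.

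The other sectors are given by $\alpha(r)Y$ and $B=\beta(r)\nabla Y$, where $Y$ is a normalized spherical harmonic of degree $\ell$, with eigenvalue $\Lambda=\ell(\ell+m)$. By Bochner's formula, the form and the squared norm are
\begin{align*}
Q_\ell&=\int\Big[P\big((D\alpha)^2+(\Lambda-r^2)\alpha^2\big)+\Lambda G\big((D\beta)^2+(\Lambda-2m)\beta^2\big)-2\Lambda\,DG\,\alpha\beta\Big]d\mu,\\
I_\ell&=\int r^2(P\alpha^2+\Lambda G\beta^2)\,d\mu .
\end{align*}
We show that $Q_\ell$ is positive definite for $\ell\geq2$, and positive definite on a hyperplane for $\ell=0,1$. Then $\dim\cN\leq1+d+\frac{d(d-1)}2=\dim\mathfrak s$. Since $U_-$ is an immersion, the lemma follows from \eqref{sym}.

\step2{A Hardy identity} For a smooth function $k(r)$, integration by parts and \eqref{DP} give
\begin{equation}\label{hardy}
\begin{gathered}
\int P\,(2kfDf-k^2f^2)\,d\mu=\int H_kPf^2d\mu,\\
H_k=-Dk+k\Big((2\xi-1)d-k+\frac{r^2}2-2(d-3)\tilde\xi\Big),
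\end{gathered}
\end{equation}
on any interval at whose ends $f$ vanishes. In particular $\int P(Df)^2d\mu\geq\int H_kPf^2d\mu$.

In Steps 3 and 4 we take $0\leq k\leq3$, with $k=0$ for $r\leq a^{1/3}$, $k=3$ for $r\geq a^{1/6}$, and $|Dk|\lesssim|\log a|^{-1}$. Then $k(d-k)\geq0$ and $(3-k)r^2=o(1)$, so Lemma \ref{lem:PG} yields
\begin{equation}\label{Hk}
H_k\geq\tfrac32r^2-o(1)(1+r^2),\qquad(1+k)^2P\leq G\qquad\text{on }(0,\infty).
\end{equation}

\step3{The case $\ell\geq2$} Here $\Lambda\geq2d\geq6$ and $\Lambda-2m\geq4$. Let
$$
\zeta=\frac{DG}{2P}=1-\frac1n\Big(d\,\xi-(d-3)\tilde\xi+\frac{r^2}2\Big).
$$
We complete the square in $4G(1-\frac\xi6)\beta^2-4\zeta P\alpha\beta$ and use \eqref{hardy}:
$$
Q_\ell\geq\int\Big[JP\alpha^2+\frac23\Lambda\xi G\beta^2\Big]d\mu,\qquad J=H_k-r^2+\Lambda\Big(1-\frac{\zeta^2P}{(1-\xi/6)G}\Big).
$$
For $r\geq a^{1/3}$ we have $\zeta^2P/G=o(1)$ by \eqref{outer}, so $J>0$ by \eqref{Hk}. For $r\leq a^{1/3}$ we have $H_k=0$ and $-\frac23\leq\zeta\leq1-\xi$, so $\zeta^2\leq1-\xi/3$. As $P\leq G$, this gives $J\geq\Lambda\xi/6-r^2\geq\xi-r^2>0$. Hence $Q_\ell$ is positive definite.

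\step4{The case $\ell=1$} Here $\Lambda=n$. Set $\theta=\alpha-\beta$ and $\eta=r\beta$, so that $\eta'=D\beta+\beta$. Then
\begin{equation}\label{square}
Q_1+\tfrac12I_1=\int\Big[P(D\theta+\eta')^2+\Big(n-\frac{r^2}2\Big)P\theta^2+2P\theta\eta'+nG\eta'^2\Big]d\mu .
\end{equation}
Indeed, by \eqref{PG}, the integrand on the right minus the one on the left equals
$$
W_-^{-1}D\big[W_-\big(nG\beta^2+P(2\theta\beta+\beta^2)\big)\big].
$$
We insert $(D\theta+\eta')^2\geq2k\theta(D\theta+\eta')-k^2\theta^2$ in \eqref{square} and apply \eqref{hardy}:
$$
Q_1+\tfrac12I_1\geq\int\Big[\Big(H_k+n-\frac{r^2}2\Big)P\theta^2+2(1+k)P\theta\eta'+nG\eta'^2\Big]d\mu .
$$
By \eqref{Hk} and $n\geq2$, the first coefficient is at least $\frac32+\frac45r^2$, and $2(1+k)P|\theta\eta'|\leq\frac32P\theta^2+\frac23G\eta'^2$. Therefore
\begin{equation}\label{lower1}
Q_1+\tfrac12I_1\geq\int\Big[\frac45r^2P\theta^2+\frac23nG\eta'^2\Big]d\mu .
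\end{equation}

We now restrict to the hyperplane $\eta(r_*)=0$, where $r_*^2=2m$. The function $f_*=r^2-2m$ solves $f_*''+(\frac{m-1}r-\frac r2)f_*'=-f_*$ and vanishes only at $r_*$. Writing $f$ as a multiple of $f_*$ on each side of $r_*$ gives $\int f^2d\mu\leq\int f'^2d\mu$ whenever $f(r_*)=0$. We apply this to $f(r)=\eta(\max(r,a^{1/3}))$ and use \eqref{outer}:
$$
\int_{a^{1/3}}^\infty(3P+nG)\eta^2d\mu\leq(1+o(1))\int nG\eta'^2d\mu .
$$
For $r\leq a^{1/3}$, since $P\leq G\asymp\xi$ and $\xi r^{m-1}$ is increasing, Cauchy-Schwarz gives
$$
(3P+nG)r^{m-1}\eta(r)^2\lesssim\int_r^{r_*}\xi s^{m-1}\eta'^2ds\lesssim\int G\eta'^2d\mu .
$$
So the interval $(0,a^{1/3})$ contributes $O(a^{1/3})\int G\eta'^2d\mu$. With $(r\theta+\eta)^2\leq\frac32r^2\theta^2+3\eta^2$ we obtain
$$
I_1=\int\big[P(r\theta+\eta)^2+nG\eta^2\big]d\mu\leq\int\Big[\frac32r^2P\theta^2+(1+o(1))nG\eta'^2\Big]d\mu .
$$
Comparing with \eqref{lower1}, we find $Q_1+\frac12I_1\geq\frac8{15}I_1$. Thus $Q_1\geq\frac1{30}I_1$ on the hyperplane.

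\step5{The case $\ell=0$} We restrict to $\alpha(r_1)=0$, where $r_1^2=19a$. On $[r_1,\infty)$ we have $(2\xi-1)d\geq\frac{27}{10}$, so the constant multiplier $k=\frac52$ gives $H_k\geq\frac65r^2$. On $(0,r_1]$ we have $PW_-\asymp r^d/a$, and the classical Hardy inequality gives
$$
\int_0^{r_1}P(D\alpha)^2d\mu\gtrsim\int_0^{r_1}P\alpha^2d\mu\geq\frac1{19a}\int_0^{r_1}r^2P\alpha^2d\mu .
$$
Hence $Q_0\geq\frac15I_0$ on this hyperplane for $a$ small.
\end{proof}

We fix such an $a$. The additional dimensions of $N$ now allow us to destabilize the expander while the shrinker remains stable.

\begin{proposition}\label{prop:spec}
Let $\dim N>d$. There are a metric $h$ on $N$ and a pair of profiles into $(N,h)$ such that:\\
$(\mathrm i)$ Shrinker. $U_-$ is stable.\\
$(\mathrm{ii})$ Expander. $L_+$ has a negative eigenvalue.
\end{proposition}

\begin{proof}
Let $\Upsilon$ be a smooth function on $[0,\psi_*]$, equal to $1$ on $[0,\psi_\infty]$ and near $\psi_*$. Near $\Sp^d\times\{0\}$ in $\Sp^d\times\R^{\dim N-d}$, consider the metric
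$$
h=\big(1+\Upsilon(\psi)|z|^2\big)h_0+|dz|^2 .
$$
Such a neighbourhood embeds in a ball of $N$. After shrinking it, we extend $h$ to $N$. The sphere $\{z=0\}$ is totally geodesic, so the maps of Lemma \ref{lem:profiles} form a pair of profiles into $N$. The second variation at $U_\pm$ is the direct sum of the one in $(\Sp^d,h_0)$ and of
$$
\int_{\R^d}\big(|\nabla z|^2+\Upsilon(\psi_\pm)|dU_\pm|^2|z|^2\big)e^{\pm|y|^2/4}dy .
$$
For $U_-$ this form is positive definite, as $\Upsilon(\psi_-)=1$. So $(\mathrm i)$ follows from Lemma \ref{lem:stable}. For $U_+$, fix a test function $z\neq0$ supported in $\{1\leq|y|\leq2\}$, and take $\Upsilon$ sufficiently negative on $\psi_+([1,2])\subset(\psi_\infty,\psi_*)$. The form is then negative on $z$, which proves $(\mathrm{ii})$.
\end{proof}

\section{Dynamical control of the flow}\label{s4}

Until Subsection \ref{ss:concl}, $U_\pm$ is an arbitrary pair of profiles into a closed manifold $(N,h)$. We fix $\kappa\in(0,1)$ so small that
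\begin{equation}\label{gap}
\operatorname{spec}L_-\cap(0,\tfrac\kappa2]=\emptyset,\qquad\operatorname{spec}L_+\cap[-\tfrac\kappa2,0)=\emptyset .
\end{equation}
Since $\cN$ has finite dimension and $C_c^\infty$ is dense in $L^2_-$, we can also fix a linear map $\Gamma:\cN\to C_c^\infty(U_-^*TN)$ with $\Pi\Gamma=\mathrm{Id}$. It plays the role of the localized unstable modes of \cite{CZ}.

\subsection{Renormalisation}

Fix a point $o\in M$ and a chart $x$ onto $\R^d$ with $x(o)=0$. Fix a smooth map $w:M\setminus\{o\}\to N$ equal to $U_\infty(x/|x|)$ for $|x|\leq3$. We let $g$ vary in a compact set $\mathcal G$ of smooth metrics on $M$, all with $g_{ij}(0)=\delta_{ij}$. The constants below are uniform over $\mathcal G$.

For $\varepsilon>0$ small, we replace $g$ by $\varepsilon^{-2}g$ and $x$ by $x/\varepsilon$. The metric now has components $g_{ij}(\varepsilon x)$, and all norms refer to it. We work on
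$$
\Omega=(M\times[-1,1])\setminus\{(o,0)\},\qquad\rho=\min\big(1,(|x|^2+|t|)^{1/2}\big),
$$
with $\rho=1$ outside the chart. The approximate solution is
$$
\bar u(x,t)=\cU\big(x,\chi(\varepsilon x)t\big)\ \text{ for }|x|\leq3/\varepsilon,\qquad\bar u=w\ \text{ elsewhere}.
$$
By Lemma \ref{lem:U} it is smooth on $\Omega$, and $|d\bar u|\lesssim\rho^{-1}$. For $|x|\leq1/\varepsilon$ we have $\bar u=\cU$, the metric is $\delta_{ij}+O(\varepsilon|x|)$, and its Christoffel symbols are $O(\varepsilon)$. Elsewhere $\tau(\bar u)$ and $\partial_t\bar u$ are $O(\varepsilon^2)$. So the error $\Psi=\tau(\bar u)-\partial_t\bar u$ satisfies $|\Psi|\lesssim\varepsilon\rho^{-1}$.

We look for $u=\exp_{\bar u}V$, where $V$ is a small section of $\bar u^*TN$. By the chain rule, $(d\exp_{\bar u})_V^{-1}(\tau(u)-\partial_tu)$ is the sum of $\Delta V-\nabla_tV$, a term linear in $\Psi$, and a term quadratic in $(d\bar u,\nabla V)$. The coefficients are smooth functions of $(\bar u,V)\in TN$. Expanding at $V=0$, we see that \eqref{flow} is equivalent to
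\begin{equation}\label{eqV}
\cL V=\Psi+NL(V),\qquad\cL=\nabla_t-\Delta-\cR_{\bar u},
\end{equation}
where $\rho^2NL(V)$ is a function of $(V,\rho\nabla V)$ that vanishes to second order at $0$ and has uniformly bounded second derivatives near $0$.

Let $\cX$ and $\cY$ be the Banach spaces of continuous sections on $\Omega$ (with $\nabla V$ continuous in the case of $\cX$) defined by the norms
$$
\|V\|_\cX=\sup_\Omega\big(\rho^{-\kappa}|V|+\rho^{1-\kappa}|\nabla V|\big),\qquad\|f\|_\cY=\sup_\Omega\rho^{2-\kappa}|f| .
$$
As $\rho\leq1$, for $V,V'$ small in $\cX$ we have
\begin{equation}\label{NL}
\|\Psi\|_\cY\lesssim\varepsilon,\qquad\|NL(V)-NL(V')\|_\cY\lesssim(\|V\|_\cX+\|V'\|_\cX)\|V-V'\|_\cX .
\end{equation}

The \emph{flat case} is the one where $M$ is replaced by Euclidean $\R^d$ and $\bar u$ by $\cU$. We then write $\cL^0$ for $\cL$. In both cases, take a parabolic cylinder of radius $\rho(x,t)/10$ around $(x,t)$ and rescale it to unit size. In a suitable orthonormal frame, $\cL$ becomes a parabolic system with scalar principal part and uniformly smooth coefficients. The local $W^{2,1}_p$ and Schauder estimates \cite{LSU} therefore hold uniformly on these cylinders, including up to $t=-1$ in terms of the initial data. We refer to them as the \emph{local estimates}. Linear equations are understood in $W^{2,1}_{p,\mathrm{loc}}(\Omega)$ for all $p<\infty$.

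\subsection{Weighted $L^\infty$ bound}

We first add a damping term in the parabolic zone,
$$
\cD(x,t)=\frac{K'}{|t|}\,\chi\Big(\frac x{R\sqrt{|t|}}\Big).
$$
It extends smoothly by zero across $\{t=0,\,x\neq0\}$, and the local estimates also apply to $\cL+\cD$. The damped equation is controlled by the comparison principle alone.

\begin{lemma}\label{lem:damped}
There are $R,K'>0$ such that the following holds for $\varepsilon$ small, and in the flat case. For $\Vin\in C^2$ and $f\in\cY$, the problem
$$
(\cL+\cD)V=f,\qquad V(-1)=\Vin
$$
has a unique solution $V\in\cX$, and $\|V\|_\cX\lesssim\|\Vin\|_{C^2}+\|f\|_\cY$.
\end{lemma}

\begin{proof}
\step1{Supersolutions} We have $|\cR_{\bar u}|\leq C_0\rho^{-2}$. By Kato's inequality, a solution satisfies $\mathcal H|V|\leq|f|$ weakly, where $\mathcal H=\partial_t-\Delta-C_0\rho^{-2}+\cD$. For $\beta\in\{0,\kappa\}$ and $R^2=2K$, set
$$
b_\beta=|x|^\beta+Kt|x|^{\beta-2}\qquad\text{on }\{|x|^2\geq R^2|t|\}.
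$$
There $K|t|\leq\frac12|x|^2$, so $b_\beta\asymp|x|^\beta$. For the Euclidean Laplacian,
$$
(\partial_t-\Delta-C_0|x|^{-2})b_\beta\geq(K-C)|x|^{\beta-2},
$$
with $C$ depending only on $d$ and $C_0$. This holds for both signs of $t$. We take $K=C+2$.

Extend $b_\beta$ to a smooth positive function on $\R^{d+1}\setminus\{0\}$ with $b_\beta(\lambda x,\lambda^2t)=\lambda^\beta b_\beta(x,t)$. For $|x|^2\leq R^2|t|$ and $|t|\leq1$, we have $b_\beta\asymp|t|^{\beta/2}$ and $\cD=K'/|t|$, and the other terms of $\mathcal Hb_\beta$ are $O(|t|^{\beta/2-1})$. So for $K'$ large, $\mathcal Hb_\beta\geq2\rho^{\beta-2}$ on $\{|x|\leq1\}$ in the flat case. The metric changes this by $O(\varepsilon\rho^{\beta-2})$. Outside $\{|x|\leq1\}$ all coefficients are bounded. Hence, for $K''$ large,
$$
\bar b_\beta=e^{K''(t+1)}\big(\chi b_\beta+1-\chi\big)\quad\text{satisfies}\quad\bar b_\beta\asymp\rho^\beta,\quad\mathcal H\bar b_\beta\geq\rho^{\beta-2}\quad\text{on }\Omega .
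$$

\step2{Existence} Solve the equation outside $\{|x|\leq1/j\}$ for $-1\leq t\leq1$, with zero boundary values and initial value $(1-\chi(jx))\Vin$. The coefficients are smooth there, and comparison gives $|V|\lesssim(\|\Vin\|_{L^\infty}+\|f\|_\cY)\bar b_\kappa$. A subsequence converges as $j\to\infty$ to a solution on $\{x\neq0\}$ with the same bound. The set $\{x=0,\,t\neq0\}$ is removable for bounded solutions, since $d\geq3$. The local estimates give the bound on $\nabla V$.

\step3{Uniqueness} Let $V\in\cX$ solve the problem with zero data. Then $V=0$ for $t<0$, by uniqueness of bounded solutions. The bound $|V|\lesssim\rho^\kappa$ and the local estimates show that $\|V(t_0)\|_{L^\infty}\to0$ as $t_0\downarrow0$. Comparison with $\bar b_0\asymp1$ on $[t_0,1]$ gives $|V|\lesssim\|V(t_0)\|_{L^\infty}$. So $V=0$.
\end{proof}

\subsection{Estimates with exponential weights}

The damping creates an error supported in the parabolic zone. We remove it in the flat case by means of \eqref{gap}.

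\begin{lemma}\label{lem:flat}
In the flat case, let $f$ be supported in $\operatorname{supp}\cD$. Assume that on the rescaled cylinder around each point $(x,t)$, the $C^{1/2}$ norm of $f$ is at most $\rho(x,t)^{\kappa-2}$. There are $c\in\cN$ and $V$, linear in $f$, such that
\begin{equation}\label{flatbd}
\cL^0V=f,\qquad V(-1)=\Gamma c,\qquad|c|+\sum_{j=0}^2\sup_\Omega\rho^{j-\kappa}|\nabla^jV|\lesssim1 .
\end{equation}
Both $c$ and $V|_{t\leq0}$ depend only on $f|_{t\leq0}$. If $L_+$ has a negative eigenvalue, there is also a solution $Z\neq0$ of $\cL^0Z=0$ that vanishes for $t\leq0$ and obeys the same bound as $V$.
\end{lemma}

\begin{proof}
\step1{The parabolic zone before the singular time} For $t<0$, let $y=x/\sqrt{|t|}$, $s=-\log|t|$ and $V(x,t)=v(y,s)$. The equation becomes
$$
\partial_sv+L_-v=F,\qquad F=|t|f,\qquad\|F(s)\|_{L^2_-}\lesssim e^{-\kappa s/2}.
$$
Since $L_-\leq0$ on $\cN$, we may set
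\begin{equation}\label{defc}
c=-\int_0^\infty e^{sL_-}\Pi F(s)\,ds .
\end{equation}
Let $V$ be the solution for $t<0$ with $V(-1)=\Gamma c$ that is bounded on compact subintervals of $[-1,0)$. Its gradient is bounded on them as well, so Duhamel's formula holds in $L^2_-$. It gives $\Pi v(s)=-\int_s^\infty e^{(s'-s)L_-}\Pi F(s')ds'$. On $\cN^\perp$ the spectrum of $L_-$ lies above $\kappa/2$. Therefore $\|v(s)\|_{L^2_-}\lesssim e^{-\kappa s/2}$. By the local estimates, $|V|\lesssim|t|^{\kappa/2}$ on $\operatorname{supp}\cD\cap\{t<0\}$.

\step2{The exterior zone} By Step 1, $f+\mathbf 1_{t<0}\cD V$ is bounded in $\cY$. Let $V'$ be the solution given by Lemma \ref{lem:damped} with this right-hand side and initial value $\Gamma c$. Then $\|V'\|_\cX\lesssim1$, and $V'=V$ for $t<0$ by uniqueness of bounded solutions. Thus
$$
\cL^0V'=f-\mathbf 1_{t>0}\cD V' .
$$

\step3{The parabolic zone after the singular time} For $t>0$, let $y=x/\sqrt t$ and $s=\log t\leq0$. The equation $\cL^0V''=\cD V'$ becomes $\partial_sv''+L_+v''=F$, now with $F=t\cD V'$. This section is supported in $\{|y|\leq2R\}$, so $\|F(s)\|_{L^2_+}\lesssim e^{\kappa s/2}$. With $\Pi_+$ the projection onto the negative eigenspaces of $L_+$, we take
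\begin{equation}\label{forward}
v''(s)=\int_{-\infty}^se^{(s'-s)L_+}(1-\Pi_+)F(s')\,ds'-\int_s^0e^{(s'-s)L_+}\Pi_+F(s')\,ds' .
\end{equation}
The negative eigenvalues lie below $-\kappa/2$, so $\|v''(s)\|_{L^2_+}\lesssim e^{\kappa s/2}$. We apply Kato's inequality and the local $L^2$ to $L^\infty$ bound on $B(x,\sqrt t)\times[t/2,t]$, where the potential is $O(1/t)$. In view of the weight $e^{|y|^2/4}$, this gives
\begin{equation}\label{gauss}
|V''(x,t)|\lesssim t^{\kappa/2}e^{-|x|^2/(16t)} .
\end{equation}
Extended by zero to $t\leq0$, $V''$ is continuous and solves $\cL^0V''=\mathbf 1_{t>0}\cD V'$ on $\Omega$. So $V=V'+V''$ solves $\cL^0V=f$ with $|V|\lesssim\rho^\kappa$, and the Schauder estimates give \eqref{flatbd}.

\step4{The free mode} If $L_+\phi=-\lambda\phi$ with $\lambda>0$ and $\phi\neq0$, then $\lambda>\kappa/2$ by \eqref{gap}. The section $Z=\mathbf 1_{t>0}\,t^\lambda\phi(x/\sqrt t)$ solves the homogeneous equation for $t>0$ and obeys the $L^2_+$ bound of Step 3. Hence it satisfies \eqref{gauss}, and we conclude in the same way.
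\end{proof}

\subsection{The linearized flow on $M$}

Let $\chi_\varepsilon(x)=\chi(\varepsilon^{1/2}x)$. For $\varepsilon$ small, $\bar u=\cU$ on the support of $\chi_\varepsilon$, and $\chi_\varepsilon=1$ on the supports of $\cD$ and $\Gamma c$.

\begin{lemma}\label{lem:linear}
For $\varepsilon$ small, there is a linear map $(\Vin,f)\mapsto(V,c)$ from $C^2\times\cY$ to $\cX\times\cN$, bounded uniformly in $\varepsilon$, such that
$$
\cL V=f,\qquad V(-1)=\Vin+\Gamma c .
$$
We write $V=S(\Vin,f)$. This map has the following properties.\\
$(\mathrm i)$ Causality. $c$ and $V|_{t\leq0}$ depend on $f$ and $\bar u$ only through their values for $t\leq0$.\\
$(\mathrm{ii})$ Continuity. Fix $\varepsilon$. Let $g_j\to g$ in $\mathcal G$ and $V_{\mathrm{in},j}\to\Vin$ in $C^2$, and let $f_j\to f$ locally uniformly on $\Omega$ with $\|f_j\|_\cY$ bounded. Then $c_j\to c$, and $(V_j,\nabla V_j)\to(V,\nabla V)$ locally uniformly.\\
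$(\mathrm{iii})$ Size of the correction.
\begin{equation}\label{csize}
|c+\Pi(\chi_\varepsilon\Vin)|\lesssim\|f\|_\cY+\varepsilon^{1/2}\|\Vin\|_{C^2}.
\end{equation}
$(\mathrm{iv})$ Kernel. If $L_+$ has a negative eigenvalue, there is $\tilde Z$ with $\|\tilde Z\|_\cX\asymp1$, $\cL\tilde Z=0$, and $\tilde Z=0$ for $t\leq0$.
\end{lemma}

\begin{proof}
\step1{Construction} Let $V_1$ be given by Lemma \ref{lem:damped} on $M$, with data $(\Vin,f)$. By the local estimates, $\cD V_1$ satisfies the assumption of Lemma \ref{lem:flat}, up to a factor $C(\|\Vin\|_{C^2}+\|f\|_\cY)$. Let $(V_2,c)$ be the corresponding solution of $\cL^0V_2=\cD V_1$. Then
$$
\cL(V_1+\chi_\varepsilon V_2)=f+\mathcal K(\Vin,f),\qquad\mathcal K(\Vin,f)=\cL(\chi_\varepsilon V_2)-\chi_\varepsilon\cL^0V_2 .
$$
On $\operatorname{supp}\chi_\varepsilon$ the metric is $O(\varepsilon^{1/2})$ close to the Euclidean one in $C^1$, and the derivatives of $\chi_\varepsilon$ are $O(\varepsilon^{1/2})$. So \eqref{flatbd} gives
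$$
\|\mathcal K(\Vin,f)\|_\cY\lesssim\varepsilon^{1/2}\big(\|\Vin\|_{C^2}+\|f\|_\cY\big).
$$
We solve $f'+\mathcal K(\Vin,f')=f$ by a Neumann series, and apply the construction to $(\Vin,f')$. This defines $V$ and $c$. Each operation is causal, which proves $(\mathrm i)$.

Under the assumptions of $(\mathrm{ii})$, the sections $V_{1,j}$ converge locally by compactness and the uniqueness in Lemma \ref{lem:damped}. The integrals \eqref{defc} and \eqref{forward}, and the Duhamel integral for $t<0$, converge by dominated convergence, and the sections $V'_j$ converge by Lemma \ref{lem:damped} again. By the Schauder estimates, $V_{2,j}$ converges locally with two spatial derivatives. So each term of the Neumann series converges locally uniformly. The series converges geometrically in $\cY$, uniformly in $j$, and $(\mathrm{ii})$ follows.

For $(\mathrm{iv})$, we have $\|\cL(\chi_\varepsilon Z)\|_\cY\lesssim\varepsilon^{1/2}$ as above, and we take $\tilde Z=\chi_\varepsilon Z-S(0,\cL(\chi_\varepsilon Z))$.

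\step2{Proof of \eqref{csize}} Let $\Theta$ denote the right-hand side of \eqref{csize}. Writing the difference of the two Laplacians in divergence form, we get
$$
\cL^0(\chi_\varepsilon V)=f_0+\sum_{i=1}^d\nabla_if_i,\qquad\rho^{2-\kappa}|f_0|+\rho^{1-\kappa}|f_i|\lesssim\Theta .
$$
Let $\phi\in\cN$ be a normalized eigenfunction with eigenvalue $\lambda\leq0$. In the variables $(y,s)$ for $t<0$, let $p(s)$ be the $L^2_-$ product of $\chi_\varepsilon V$ with $\phi$. Since $\phi\in H^1_-$ and $\rho\geq|t|^{1/2}$, we have $|p'+\lambda p|\lesssim\Theta e^{-\kappa s/2}$. Moreover $p(s)\to0$, because $|V|\lesssim\|V\|_\cX e^{-\kappa s/2}\langle y\rangle^\kappa$. Integrating $(e^{\lambda s}p)'$ over $(0,\infty)$ gives $|p(0)|\lesssim\Theta$. As $\Pi(\chi_\varepsilon V(-1))=c+\Pi(\chi_\varepsilon\Vin)$, this is \eqref{csize}.
\end{proof}

\subsection{The nonlinear flow}

If $L_+$ has no negative eigenvalue, we put $\tilde Z=0$.

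\begin{proposition}\label{prop:nonlinear}
There is $\delta_0>0$ such that the following holds. Let $\Vin$ be smooth, and let $\varepsilon$, $\|\Vin\|_{C^2}$ and $|\gamma|$ be at most $\delta_0$. Then the equation
\begin{equation}\label{fixed}
V=S\big(\Vin,\Psi+NL(V)\big)+\gamma\tilde Z
\end{equation}
has a unique small solution $V^\gamma\in\cX$. The map $u^\gamma=\exp_{\bar u}V^\gamma$ is a conservative weak solution on $M\times[-1,1]$, is smooth on $\Omega$, and satisfies
\begin{equation}\label{bounds}
u^\gamma(-1)=\exp_{\bar u(-1)}(\Vin+\Gamma c),\qquad\operatorname{dist}(u^\gamma,\bar u)\lesssim\rho^\kappa,\qquad|du^\gamma|^2+|\partial_tu^\gamma|\leq C\rho^{-2},
\end{equation}
where $C$ may depend on $\Vin$. The correction $c$ and the restriction $u^\gamma|_{t\leq0}$ do not depend on $\gamma$. For fixed $\varepsilon$, $c$ is continuous in $(g,\Vin)$, and
\begin{equation}\label{cnl}
|c+\Pi(\chi_\varepsilon\Vin)|\lesssim\varepsilon^{1/2}+\|\Vin\|_{C^2}^2 .
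\end{equation}
If $\tilde Z\neq0$ and $\gamma\neq\gamma'$, then $u^\gamma(t)\neq u^{\gamma'}(t)$ for all small $t>0$.
\end{proposition}

\begin{proof}
\step1{The fixed point} By \eqref{NL} and Lemma \ref{lem:linear}, the right-hand side of \eqref{fixed} is a contraction of a fixed small ball of $\cX$, and $\|V^\gamma\|_\cX\lesssim\varepsilon+\|\Vin\|_{C^2}+|\gamma|$. The fixed point solves \eqref{eqV}. The Picard iterates starting from $0$ converge geometrically, uniformly in the parameters. So the independence of $\gamma$ and the continuity follow from $(\mathrm i)$ and $(\mathrm{ii})$ of Lemma \ref{lem:linear}. Taking $\gamma=0$ in \eqref{csize} and using \eqref{NL} gives \eqref{cnl}.

\step2{Regularity and conservation laws} We have $|du^\gamma|\lesssim\rho^{-1}$. Parabolic regularity for the semilinear system, on the rescaled cylinders, gives smoothness on $\Omega$ and \eqref{bounds}. The region $\{\rho\leq r\}$ has measure $O(r^{d+2})$ for small $r$. Since $d\geq3$, it follows that $\partial_tu^\gamma\in L^2$. By dominated convergence, $u^\gamma\in C([-1,1];H^1)$.

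The equation and the laws \eqref{laws} hold classically on $\Omega$. Multiply a test function by a cutoff that vanishes for $\rho\leq r$ and equals $1$ for $\rho\geq2r$. By \eqref{bounds}, the terms containing derivatives of the cutoff are $O(r^{-4})$ on a set of measure $O(r^{d+2})$. Their integrals tend to zero with $r$. Hence $u^\gamma$ is a conservative weak solution.

\step3{The solutions are distinct} If $\tilde Z\neq0$, then \eqref{fixed} determines $\gamma$ from $V^\gamma$. So $u^\gamma\neq u^{\gamma'}$. If the two maps agreed along a sequence $t_j\downarrow0$, they would agree for all $t>0$ by uniqueness of smooth solutions. This is impossible, since they agree for $t\leq0$.
\end{proof}

\subsection{Conclusion}\label{ss:concl}

In both theorems, the profiles are given by angle functions $\psi_\pm(r)$, with $\psi_-(0)=0$ and common limit $\psi_\infty$. We choose the chart so that $g_{ij}(0)=\delta_{ij}$. Given a homotopy class, take a smooth representative equal to the pole $\{\psi=0\}$ for $|x|\leq5$, in the coordinates before rescaling. We obtain $w$ by replacing it there with the map whose angle equals $\psi_\infty$ for $|x|\leq3$ and $0$ for $|x|\geq4$. Contracting the angle function to zero shows that $\bar u(-1)$ belongs to the given class.

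\begin{proof}[Proof of Theorem \ref{th1}]
We use the metric and the profiles of Proposition \ref{prop:spec}. Let $\delta>0$ be small, let $\varepsilon=\delta^4$, and set
$$
\mathcal O=\big\{\exp_{\bar u(-1)}V:\ V\text{ smooth},\ \|V\|_{C^2}<\delta^2\big\}.
$$
This is a nonempty $C^2$ open subset of the homotopy class. Fix $u_0\in\mathcal O$. We adjust the time, the location and the orientation of the singularity so that the correction $c$ vanishes.

\step1{The parameters} For $X=b+\lambda y+Ay\in\mathfrak s$ with $|X|\leq\delta$, define in the rescaled chart
$$
\Phi_X(x)=x+\chi(\varepsilon x)\big(b+e^\lambda g(\varepsilon b)^{-1/2}e^Ax-x\big),
$$
where $g(\cdot)$ is the matrix $(g_{ij})$. Extended by the identity, $\Phi_X$ is a diffeomorphism of $M$. The metric $g_X=e^{-2\lambda}\Phi_X^*g$ has components $\delta_{ij}$ at $o$ in the original chart. These metrics lie in a compact set $\mathcal G$ that does not depend on $\delta$. Define $\Vin(X)$ by
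$$
u_0\circ\Phi_X=\exp_{\bar u(-1)}\Vin(X).
$$
For $|x|\leq3/\varepsilon$, the derivatives of order $j$ of $\Phi_X-\mathrm{Id}$ are $O(\delta\langle x\rangle^{1-j})$, and those of $\bar u(-1)$ are $O(\langle x\rangle^{-j})$. On $\operatorname{supp}\chi_\varepsilon$ we have $\Phi_X(x)=x+X(x)+O(\delta^2\langle x\rangle)$. Hence
\begin{equation}\label{data}
\|\Vin(X)\|_{C^2}\lesssim\delta,\qquad\Vin(X)=dU_-(X)+O(\delta^2)\quad\text{on }\operatorname{supp}\chi_\varepsilon .
\end{equation}

\step2{The Brouwer argument} We apply Proposition \ref{prop:nonlinear} to $g_X$ and $\Vin(X)$. The correction $c(X)$ is continuous in $X$. By \eqref{cnl}, \eqref{data} and the decay of the Gaussian weight,
$$
c(X)=-dU_-(X)+O(\delta^2).
$$
Since $U_-$ is stable, $dU_-:\mathfrak s\to\cN$ is invertible. For $\delta$ small, independently of $u_0$, the map $X\mapsto X+(dU_-)^{-1}c(X)$ sends the ball $\{|X|\leq\delta\}$ into itself. It has a fixed point $X$, and $c(X)=0$.

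\step3{Return to the original variables} For this $X$, Proposition \ref{prop:nonlinear} gives solutions $\tilde u^\gamma$, $0\leq\gamma\leq\delta_0$, for the metric $\varepsilon^{-2}g_X$. They all equal $u_0\circ\Phi_X$ at time $-1$. Let
$$
T=e^{2\lambda}\varepsilon^2,\qquad x_*=\Phi_X(o),\qquad u^\gamma(\cdot,t)=\tilde u^{\delta_0\gamma}\Big(\Phi_X^{-1}(\cdot),\frac tT-1\Big),\quad\gamma\in[0,1].
$$
These maps solve \eqref{flow} on $(M,g)$ with initial value $u_0$. The bounds \eqref{typeI} and \eqref{asym} follow from \eqref{bounds} and the scale invariance of $\cU$. As $U_\infty$ is not constant, $u^\gamma(T)$ is discontinuous at $x_*$, so $T$ is the blow-up time. Properties $(\mathrm{ii})$ and $(\mathrm{iii})$ follow from Proposition \ref{prop:nonlinear}, because $\tilde Z\neq0$ by Proposition \ref{prop:spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose $\ell\geq1$ such that $\nu=\ell(\ell+m)$ satisfies $4\nu>m^2$. For $3\leq d\leq6$ we take $\ell=1$. A suitably normalized orthogonal basis of spherical harmonics of degree $\ell$ defines a harmonic map $Y:\Sp^{d-1}\to\Sp^{q-1}$ with $|dY|^2=\nu$. For $\ell=1$ it is the identity, and $q=d$. For $U(r\omega)=(\sin\psi(r)\,Y(\omega),\cos\psi(r))\in\Sp^q$, the equation in \eqref{profile} becomes \eqref{round} below. Lemma \ref{lem:round} thus provides two pairs of profiles $(U_-,U_+^0)$ and $(U_-,U_+^1)$ with the same shrinker. These maps are smooth at $y=0$, being Lipschitz weak solutions.

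We choose the same $w$, $\kappa$, $\Gamma$, $\cD$ and $\varepsilon$ for both pairs, and apply Proposition \ref{prop:nonlinear} with $\Vin=0$ and $\gamma=0$. The two approximate solutions agree for $t\leq0$. By causality, so do the Picard iterates, and hence the two solutions $u^0,u^1$. Their common initial value $u_0=\exp_{\bar u(-1)}\Gamma c$ is smooth and lies in the given class. As $t\downarrow0$, the points $u^0(o,t)$ and $u^1(o,t)$ tend to opposite poles. Scaling back, we obtain $(\mathrm i)$, $(\mathrm{ii})$ and $(\mathrm{iii})$ with $T=\varepsilon^2$.

Let $\ell=1$. After the singular time, each solution is homotopic to its approximate solution. Linear interpolation of the angle functions shows that the first is homotopic to $\bar u(-1)$. The second differs from the first only on a ball, where its angle starts from $\pi$ instead of $0$. The two restrictions to this ball glue to a map $\Sp^d\to\Sp^d$ of degree $\pm1$. So the two solutions have different degrees modulo $2$.
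\end{proof}

\section{Appendix}

The following lemma is essentially contained in \cite{Fa,Ga,GR}; see also \cite{Il,BB}. We give a proof of the form that we use. All integrals are taken with respect to $dr/r$.

\begin{lemma}\label{lem:round}
Let $\nu=\ell(\ell+m)$ with $4\nu>m^2$. The equation
\begin{equation}\label{round}
W_\pm^{-1}D(W_\pm D\psi)=\nu\sin\psi\cos\psi
\end{equation}
has a solution $\psi_-$ for the sign $-$, and two solutions $\psi_+^0,\psi_+^1$ for the sign $+$, with the following properties. They are $C^1$ on $[0,\infty)$, with $\psi_-(0)=\psi_+^0(0)=0$ and $\psi_+^1(0)=\pi$. They satisfy $D\psi=O(r^{-2})$ at infinity and have the same limit $\psi_\infty\in(0,\pi)$.
\end{lemma}

\begin{proof}
For $c\geq0$ and either sign, let $\psi$ be the regular solution with $\psi\sim(cr)^\ell$ at $0$. It is global and depends continuously on $c$. Put $v=\psi-\pi/2$, so that $D(W_\pm Dv)=-\nu W_\pm\sin v\cos v$. The quantities
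$$
A_-(c)=\lim_{r\to\infty}W_-Dv=-\nu\int_0^\infty W_-\sin v\cos v,\qquad A_+(c)=\lim_{r\to\infty}v
$$
are defined for the respective signs. They are continuous in $c$, the first by dominated convergence and the second by the bound \eqref{tail}.

\step1{Large $c$} As $c\to\infty$, $v(r/c)$ converges in $C^1_{\mathrm{loc}}$ to a solution of $D^2v+mDv+\nu\sin v\cos v=0$ that leaves $-\pi/2$. Along this solution, $(Dv)^2+\nu\sin^2v$ decreases strictly from $\nu$. So $|v|<\pi/2$ and $(v,Dv)\to0$. Since $4\nu>m^2$, it has infinitely many simple zeros. Hence, for both signs, the number of zeros of $v$ in $(0,1)$ tends to infinity with $c$.

For the sign $-$, the same quantity is nonincreasing while $r^2\leq2m$. So $(v,Dv)(1)\to0$, and $v\to0$ locally uniformly on $[1,\infty)$ as $c\to\infty$.

\step2{Sign changes} The numbers
$$
\nu\int_R^\infty W_-(r)\int_R^rW_-^{-1},\qquad\nu\int_R^\infty W_+^{-1}(r)\int_R^rW_+
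$$
are $O(R^{-2})$. Fix $R>1$ such that both are at most $\frac13$. Suppose that $v(R)=0$, and let $p=W_\pm(R)Dv(R)\neq0$. We integrate the equation twice and use $|\sin v\cos v|\leq|v|$. For the respective signs this gives
$$
|W_-Dv(r)-p|\leq\tfrac13\sup_{[R,r]}|W_-Dv|,\qquad\Big|v(r)-p\int_R^rW_+^{-1}\Big|\leq\tfrac13\sup_{[R,r]}|v| .
$$
In both cases it follows that $A_\pm(c)$ is nonzero and has the sign of $p$.

The zeros of $v$ are simple. So their number in $(0,R]$ is locally bounded in $c$, and changes only by one unit, at values of $c$ for which $v(R)=0$. By Step 1, there are $c_j\to\infty$ for which the $j$-th zero is at $R$. The signs of $A_\pm(c_j)$ then alternate.

\step3{Matching} By Step 2, $A_-$ has arbitrarily large zeros. At these zeros, $|Dv|\leq\nu W_-^{-1}\int_r^\infty W_-\lesssim r^{-2}$ for $r\geq1$, uniformly in $c$. With Step 1, this shows that $v(\infty)$ exists and tends to $0$ along these zeros. On the other hand, $A_+(0)=-\pi/2$ and $A_+$ takes a positive value. So the range of $A_+$ contains an interval $[-\delta,\delta]$ with $0<\delta<\pi/2$.

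Choose a zero of $A_-$ with $|v(\infty)|\leq\delta$. This defines $\psi_-$ and $\psi_\infty$. For the sign $+$ there are then solutions $\psi_+^0$ and $\hat\psi$ that vanish at $0$ and tend to $\psi_\infty$ and $\pi-\psi_\infty$ respectively. We set $\psi_+^1=\pi-\hat\psi$.
\end{proof}

\end{document}
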